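\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Circle maps of low regularity]{Lebesgue measure of the exceptional set of circle maps of low regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $f$ be a map of the circle and $R_\delta$ the rotation by $\delta$. The exceptional set $\E_f$ consists of those $\delta$ for which $R_\delta\circ f$ fails to be asymptotically periodic. It is negligible for piecewise affine contractions with constant slope, whereas by theorems of Arnold and Herman it has positive measure for smooth diffeomorphisms. We show that the critical regularity for Arnold's theorem is $3/2$, well inside the range where Denjoy's theorem fails. If $s>3/2$ and $f$ is close to the identity in $H^s$ or in $C^s$, then $R_\delta\circ f$ is $C^{1+\alpha}$-conjugate to an irrational rotation for all $\delta\in[0,1]$ outside a set of small measure. This is false in both scales for every $s<3/2$. Moreover, for $s>3/2$ the exceptional set has positive measure for an open and dense set of $H^s$ diffeomorphisms. We deduce the positive results from a stability theorem for the set of linearizable parameters.
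\end{abstract}

\maketitle

\section{Introduction}

Let $\Tt=\Rr/\Zz$ and $R_\delta(x)=x+\delta$. To a map $f\colon\Tt\to\Tt$ we associate the family
$$
f_\delta=R_\delta\circ f,\qquad \delta\in\Rr.
$$
Call a map \textit{asymptotically periodic} if it has finitely many periodic orbits and each of its $\omega$-limit sets is one of them. Following Gaiv\~ao \cite{G22}, we study the size of the \textit{exceptional set}
$$
\E_f=\{\delta\in\Rr\colon f_\delta\text{ is not asymptotically periodic}\}.
$$

For singular maps this set tends to be small. If $f$ is a piecewise affine contraction with constant slope, then $\E_f$ has measure zero \cite{NPR18} and even Hausdorff dimension zero \cite{G22}. The parameters with irrational rotation number also form a null set for critical circle maps \cite{S88} and for piecewise smooth homeomorphisms with one break point \cite{KV91}; see \cite{Gh21} for piecewise affine homeomorphisms with two breaks.

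For smooth diffeomorphisms the set is large. Arnold \cite{A61} proved that the measure of $\E_f\cap[0,1]$ tends to $1$ as an analytic map $f$ tends to the identity, and Herman \cite{H77} proved that it is positive for every $C^3$ diffeomorphism. These results come from linearizing the maps $f_\delta$ with Diophantine rotation number. That theory reaches down to about two derivatives \cite{SK89,KO89}, and it cannot go further: for every $\varepsilon>0$ and every irrational rotation number there is a $C^{2-\varepsilon}$ diffeomorphism with a wandering interval \cite[Chapter X]{H79}. To our knowledge, it has not been known whether Arnold's theorem holds in any H\"older class below $C^2$.

We show that it does, and we find the critical exponent. For $s>3/2$, let $\Diff^s$ be the space of orientation-preserving $C^1$ diffeomorphisms $f$ of $\Tt$ whose lift $F$ satisfies $F-\id\in H^s(\Tt)$, with the topology of the Sobolev space $H^s$.

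\begin{thmx}\label{thmA}
Let $s>3/2$. Then
$$
\Leb(\E_f\cap[0,1])\to1\quad\text{as $f\to\id$ in $\Diff^s$}.
$$
Moreover, $\Leb(\E_f)>0$ for every $f$ in an open and dense subset of $\Diff^s$.
\end{thmx}

Since $C^{s'}\subset H^s$ for $s'>s$, the first assertion also holds in every H\"older class $C^{s'}$ with $s'>3/2$.

Theorem~\ref{thmA} is a consequence of the following statement, which is valid near every diffeomorphism. Given $\alpha\in(0,1)$, let $\LL_f$ be the set of $\delta\in[0,1]$ such that $f_\delta$ is conjugate to an irrational rotation by a $C^{1+\alpha}$ diffeomorphism. Clearly $\LL_f\subset\E_f$.

\begin{thmx}\label{thmB}
For every $s>3/2$ there is $\alpha>0$ such that, for every $f_*\in\Diff^s$,
$$
\Leb(\LL_{f_*}\setminus\LL_f)\to0\quad\text{as $f\to f_*$ in $\Diff^s$}.
$$
\end{thmx}

The exponent $3/2$ cannot be lowered in either scale.

\begin{thmx}\label{thmC}
There are $c_0>0$ and a sequence of $C^\infty$ diffeomorphisms $f_K$ that converges to the identity in $C^s$ and in $H^s$ for every $s<3/2$, such that
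$$
\Leb(\E_{f_K}\cap[0,1])\le1-c_0\quad\text{for all $K$}.
$$
\end{thmx}

A piecewise smooth homeomorphism with a break belongs to $H^s$ exactly when $s<3/2$. So in the Sobolev scale, where the failure below $3/2$ can also be read off from \cite{KV91}, positive measure appears as soon as breaks are excluded. We do not decide the endpoint $s=3/2$, nor whether $\Leb(\E_f)>0$ for \emph{every} $f\in\Diff^s$ with $s>3/2$.

The number $3/2$ is suggested by the linearized problem. The cohomological equation for $\varphi=\log f'$ over $R_\omega$ has a continuous solution for almost every $\omega$ if $\sum_k|\hat\varphi(k)|\log(2+|k|)<\infty$, and this holds when $\varphi$ has more than half a derivative in $L^2$. One gains half a derivative over the estimate for a fixed $\omega$ by averaging in $\omega$. In the nonlinear problem the linearizing coordinate changes with the parameter, so there are no fixed Fourier coefficients to average. We replace the averaging by a maximal inequality (Lemma~\ref{lem:max}) that holds for the nonlinear family itself.

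That inequality combines known devices. The cylinder glued by $f$, with a complex parameter, is the one behind Arnold's complex rotation number (see \cite{BG15}). The partial isometry built from the Cauchy--Riemann operators, and the use of boundary behaviour of its resolvent, follow Forni's treatment of the cohomological equation on translation surfaces \cite{F97}. Passing a deterministic threshold by discarding parameters is familiar from the spectral theory of slowly decaying potentials \cite{CK98,DK99}.

Section~\ref{prelim} contains the maximal inequality and the distortion estimates that follow from it. We prove Theorem~\ref{thmB} in Section~\ref{proofB} and derive Theorem~\ref{thmA} in Section~\ref{proofA}. Section~\ref{proofC}, which is independent of the others, contains the proof of Theorem~\ref{thmC}.

\section{Preliminary results}\label{prelim}

Fix $s>3/2$ and set
\begin{equation}\label{constants}
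\beta=\min\Big\{\frac{s-3/2}{3},\frac1{10}\Big\},\quad \nu=\Big\lceil\frac{256}{\beta}\Big\rceil,\quad \alpha=\frac{\beta}{\nu^2},\quad \eta=\frac{\alpha}{10},\quad c=\frac{\beta}{16\nu}.
\end{equation}
This $\alpha$ is the exponent in Theorem~\ref{thmB}. We write $\|x\|$ for the distance from $x$ to $\Zz$. For a function $\psi$ on $\Tt$ we put
$$
\osc(\psi;\ell)=\sup_{\|x-x'\|\le\ell}|\psi(x)-\psi(x')|,\qquad
\|\psi\|_{C^\alpha}=\|\psi\|_\infty+\sup_{\ell>0}\frac{\osc(\psi;\ell)}{\ell^{\alpha}}.
$$
We often use that $\osc(\psi;k\ell)\le k\osc(\psi;\ell)$ for positive integers $k$.

Let $f\in\Diff^s$ have lift $F$, and put $F_\delta=F+\delta$ and $\varphi=\log f'$. Composition with a Lipschitz function preserves $H^\sigma$ for $0<\sigma<1$. Hence the norm
$$
A=\|\varphi\|_{H^{1/2+3\beta}}
$$
is finite, and locally bounded on $\Diff^s$. Throughout, $N$ runs over $1,2,4,\ldots$, and $\varphi_N$ is the part of the Fourier series of $\varphi$ with frequencies $N\le|k|<2N$. The series $\hat\varphi(0)+\sum_N\varphi_N$ converges uniformly to $\varphi$, and for an absolute constant $C$,
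\begin{equation}\label{dyadic}
\|\varphi_N\|_{H^{1/2}}\le CAN^{-3\beta},\qquad \|\varphi_N'\|_\infty\le CAN,\qquad\|\varphi_N''\|_\infty\le CAN^2.
\end{equation}
Given $\delta$, let
$$
S_j\psi=\sum_{i=0}^{j-1}\psi\circ f_\delta^i,\qquad z_j=f_\delta^j(0).
$$
In particular, $S_j\varphi=\log (f_\delta^j)'$.

Let $\V$ be the space of complex Lipschitz functions $g(x,r)$ on the cylinder $Z=\Tt\times[0,1]$ that satisfy
$$
g(f(x),1)=g(x,0)\quad\text{for all }x\in\Tt.
$$
For $g\in\V$, $\delta\in\Rr$, $y>0$ and a trigonometric polynomial $\psi$, define
$$
D_{\delta,y}(g)=\frac1y\|g_r-\delta g_x\|_2^2+y\|g_x\|_2^2,\qquad L_\psi(g)=\int_\Tt g(x,0)\psi'(x)\,dx,
$$
where the norms are those of $L^2(Z)$. Let $M_\psi(\delta)$ be the least $M\in[0,\infty]$ such that
$$
|L_\psi(g)|\le M\,D_{\delta,y}(g)^{1/2}\quad\text{for all $g\in\V$ and $0<y\le1$}.
$$

\begin{lem}\label{lem:max}
There is an absolute constant $C$ such that, for every $\lambda>0$,
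$$
\Leb\{\delta\in[0,1]\colon M_\psi(\delta)>\lambda\}\le C\lambda^{-2}\|\psi\|_{H^{1/2}}^2.
$$
\end{lem}

\begin{proof}
For $g\in\V$, Stokes' formula and the change of variables $x\mapsto f(x)$ give
$$
\int_Z(g_r\bar g_x-g_x\bar g_r)=\int_\Tt (g\bar g_x)(x,1)\,dx-\int_\Tt (g\bar g_x)(x,0)\,dx=0.
$$
Thus $\langle g_r,g_x\rangle$ is real, and so
\begin{equation}\label{isotropy}
\|g_r-(\delta\pm iy)g_x\|_2^2=y\,D_{\delta,y}(g).
\end{equation}
In particular $\|g_r\pm ig_x\|_2=\|\nabla g\|_2$. The map $V\colon g_r+ig_x\mapsto g_r-ig_x$ is therefore a well-defined isometry on a subspace of $L^2(Z)$. Extend it to the closure of this subspace by continuity, and by zero on the orthogonal complement. Then $\|V\|\le1$.

The trace inequality gives $|L_\psi(g)|\le C\|\psi\|_{H^{1/2}}\|\nabla g\|_2$. Hence there is $\xi\in L^2(Z)$ with $\|\xi\|_2\le C\|\psi\|_{H^{1/2}}$ such that $L_\psi(g)=\langle v,\xi\rangle$ for all $g\in\V$, where $v=g_r+ig_x$. We have
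$$
g_r-(\delta-iy)g_x=\frac{1+y+i\delta}{2}\,(1-\zeta V)v,\qquad \zeta=\frac{y-1+i\delta}{y+1+i\delta}.
$$
Since $1-|\zeta|^2=4y/|1+y+i\delta|^2$, equation \eqref{isotropy} becomes
$$
\|(1-\zeta V)v\|_2^2=(1-|\zeta|^2)D_{\delta,y}(g).
$$
Put $w=(1-\bar\zeta V^*)^{-1}\xi$. Then $L_\psi(g)=\langle(1-\zeta V)v,w\rangle$, and
$$
(1-|\zeta|^2)\|w\|_2^2\le\|w\|_2^2-\|\bar\zeta V^*w\|_2^2=\operatorname{Re}\big\langle(1+\bar\zeta V^*)(1-\bar\zeta V^*)^{-1}\xi,\xi\big\rangle.
$$
Denote the last expression by $U(\delta+iy)$. It is a nonnegative harmonic function on the upper half-plane with $U(i)=\|\xi\|_2^2$. By the Cauchy--Schwarz inequality,
$$
M_\psi(\delta)^2\le\sup_{0<y\le1}U(\delta+iy).
$$
By the Herglotz representation and the Hardy--Littlewood maximal theorem, the right side exceeds $\lambda^2$ on a subset of $[0,1]$ of measure at most $CU(i)/\lambda^2$.
\end{proof}

Fix now $B\ge2$ and $\lambda,\gamma>0$.

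\begin{defn}
A parameter $\delta\in[0,1]$ is \textit{good} if
\begin{enumerate}
\item $M_{\varphi_N}(\delta)\le\lambda N^{-2\beta}$ for every $N$;
\item $\|z_q\|\ge\gamma q^{-1-\eta}$ for every $q\ge1$ such that $\max_{j\le q}\|S_j\varphi\|_\infty\le4B$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:good}
The parameters in $[0,1]$ that are not good form a set of measure at most $C(A^2\lambda^{-2}+e^{4B}\gamma)$, where $C$ depends only on $s$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:max} and \eqref{dyadic}, condition (1) fails on a set of measure at most $C\sum_NA^2\lambda^{-2}N^{-2\beta}$.

Fix $q$. The function $\delta\mapsto F_\delta^q(0)$ is increasing and $C^1$, and it maps $[0,1]$ onto an interval of length $q$. The points of this interval within $\gamma q^{-1-\eta}$ of $\Zz$ have measure at most $2\gamma q^{-\eta}$. If $\max_{j\le q}\|S_j\varphi\|_\infty\le4B$, then
$$
\partial_\delta F_\delta^q(0)=\sum_{j=1}^q(f_\delta^{q-j})'(z_j)\ge qe^{-4B}.
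$$
So (2) fails for this $q$ on a set of measure at most $2\gamma e^{4B}q^{-1-\eta}$. Now sum over $q$.
\end{proof}

For the rest of this section we fix a good parameter $\delta$ and an integer $n\ge2$, and we assume that
\begin{equation}\label{hyp}
\|S_j\varphi\|_{C^\alpha}\le B\quad\text{for }0\le j\le n.
\end{equation}
We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $s,B,\lambda,\gamma$ and an upper bound for $A$. The letter $C$ denotes constants of this kind. They do not depend on $n$ or $\delta$.

The identity
\begin{equation}\label{cocycle}
S_{i+j}\varphi=S_i\varphi+S_j\varphi\circ f_\delta^i
\end{equation}
shows that $\|S_j\varphi\|_\infty\le4B$ and $\|S_j\varphi\|_{C^\alpha}\lesssim1$ for $j\le4n$. Thus the maps $f_\delta^j$ with $|j|\le4n$ are uniformly bi-Lipschitz. By condition (2),
\begin{equation}\label{separation}
\|z_j-z_i\|\gtrsim(j-i)^{-1-\eta}\quad\text{for }0\le i<j\le4n.
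\end{equation}
Put $\ell_m=m^{-1+\eta}$.

\begin{lem}\label{lem:orbits}
Let $2\le m\le n$. For $x\in\Tt$ write $x_j=f^j_\delta(x)$.
\begin{enumerate}
\item For every $x$, the points $x_0,\ldots,x_{2m}$ are $C\ell_m$-dense in $\Tt$.
\item For every $x$, an arc of length $\ell_m$ contains $x_j$ for at most $Cm^{2\eta}$ indices $0\le j\le2m$.
\item There is an integer $q$ with $m^{1-\eta}\lesssim q<2m$ such that $\|x_q-x\|\lesssim\ell_m$ for every $x$.
\end{enumerate}
\end{lem}

\begin{proof}
We recall the construction of the dynamical partition. Call a pair $(q,q')$ \textit{admissible} if, with $I=[0,z_q)$ and $I'=[z_{q'},0)$, the arcs
$$
f_\delta^j(I),\quad 0\le j<q',\qquad\qquad f_\delta^j(I'),\quad 0\le j<q,
$$
partition $\Tt$. The pair $(1,1)$ is admissible. Suppose that $(q,q')$ is admissible and $q+q'<m$. Applying $f_\delta$ to the partition gives $f_\delta^{q'}(I)\cup f_\delta^q(I')=I\cup I'$. By \eqref{separation}, the point $z_{q+q'}$ is therefore interior to $I$ or to $I'$. In the first case $I=[0,z_{q+q'})\cup f_\delta^q(I')$, so $(q+q',q')$ is admissible. In the second case $(q,q+q')$ is admissible. In this way we reach an admissible pair with $m\le q+q'<2m$.

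For this pair, the bi-Lipschitz bounds and \eqref{separation} give
$$
q^{-1-\eta}\lesssim|I|\lesssim1/q',\qquad (q')^{-1-\eta}\lesssim|I'|\lesssim1/q.
$$
Hence $q,q'\gtrsim m^{1/(1+\eta)}\ge m^{1-\eta}$, and all arcs of the partition have length $\lesssim\ell_m$. So $z_0,\ldots,z_{2m-1}$ are $C\ell_m$-dense.

Given $x$, choose $i<2m$ with $\|x-z_i\|\lesssim\ell_m$. Then $\|x_j-z_{i+j}\|\lesssim\ell_m$ for $j\le2m$. Item (1) follows because $z_{i+j}=f_\delta^i(z_j)$ and $f_\delta^i$ is a Lipschitz surjection. Item (2) follows from \eqref{separation}. Item (3) follows from $\|z_{i+q}-z_i\|\lesssim|I|$.
\end{proof}

The next lemma takes the place of Denjoy's distortion estimate. It is the only point where the maximal inequality enters.

\begin{lem}\label{lem:high}
Let $2\le m\le n$ and $1\le i\le2m$. For every $N$ and every $\ell>0$,
\begin{align}
\osc(S_i\varphi_N;\ell_m)&\lesssim m^{2\eta}N^{-\beta},\label{high}\\
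\osc(S_i\varphi;\ell)&\lesssim m^{2\eta}(m\ell)^{\beta/2}.\label{holder}
\end{align}
\end{lem}

\begin{proof}
Let $J$ be an arc of length $|J|\le\ell_m$, and let $\tau$ be the tent function of height $1$ supported on $J$. Let $p\ge1$. Let $\theta\colon\Zz\to[0,1]$ vanish outside $\{0,\ldots,i-1\}$, be nonzero at no more than $4p$ integers, and satisfy $|\theta(j+1)-\theta(j)|\le2/p$. Extend $\theta$ to $\Rr$ by linear interpolation, and define
$$
g(x,r)=\sum_{j=0}^{i}\theta(j-r)\,\tau_j(x+\delta r),\qquad \tau_j=\tau\circ f_\delta^{-j}.
$$
Since $\tau_j(f(x)+\delta)=\tau_{j-1}(x)$ and $\theta(-1)=\theta(i)=0$, we have $g\in\V$. Moreover,
$$
g_r-\delta g_x=-\sum_j\theta'(j-r)\,\tau_j(x+\delta r),\qquad g_x=\sum_j\theta(j-r)\,\tau_j'(x+\delta r).
$$
At most $8p$ terms of these sums are not identically zero. By Lemma~\ref{lem:orbits}(2), at most $Cm^{2\eta}$ of them are nonzero at any given point. The bi-Lipschitz bounds give $\|\tau_j\|_2^2\lesssim|J|$ and $\|\tau_j'\|_2^2\lesssim1/|J|$. Therefore
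$$
\|g_r-\delta g_x\|_2^2\lesssim m^{2\eta}|J|/p,\qquad\|g_x\|_2^2\lesssim m^{2\eta}p/|J|.
$$
With $y=|J|/p\le1$ we get $D_{\delta,y}(g)\lesssim m^{2\eta}$. On the other hand, a change of variables and an integration by parts give
$$
L_{\varphi_N}(g)=-\int_J\tau'\sum_j\theta(j)\,\varphi_N\circ f_\delta^j\,dx.
$$
As $\delta$ is good, this integral is $\lesssim m^\eta N^{-2\beta}$ in absolute value.

The indicator function of $\{0,\ldots,i-1\}$ is a sum of $O(\log 2m)$ functions $\theta$ of this type. Indeed, let $d(j)=\max\{0,\min\{j+1,i-j\}\}$, and let $P$ be the least power of $2$ with $P\ge i$. Take the functions $\min\{1,d/p\}-\min\{1,d/(2p)\}$ for $p=1,2,4,\ldots,P/2$, together with $d/P$. We conclude that
\begin{equation}\label{haar}
\Big|\int_J\tau'\,S_i\varphi_N\,dx\Big|\lesssim m^\eta N^{-2\beta}\log2m.
\end{equation}
The left side is the difference between the averages of $S_i\varphi_N$ over the two halves of $J$.

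Now let $x$ lie in an arc $J_0$ of length $\ell_m$. Bisect $J_0$ repeatedly, always keeping a half that contains $x$, until the length is at most $1/(mN^2)$. This takes $O(\log 2mN)$ steps, and \eqref{haar} bounds the change of the average at each step. By \eqref{dyadic},
\begin{equation}\label{trivial}
\|(S_i\varphi_N)'\|_\infty\lesssim mN,
\end{equation}
so $S_i\varphi_N$ varies by at most $C/N$ on the last arc. Hence $S_i\varphi_N(x)$ differs from the average over $J_0$ by at most
$$
Cm^\eta N^{-2\beta}\log(2m)\log(2mN)+C/N\lesssim m^{2\eta}N^{-\beta}.
$$
This proves \eqref{high}.

If $m\ell\le1$, then $\ell\le\ell_m$, and \eqref{high} and \eqref{trivial} give
$$
\osc(S_i\varphi;\ell)\lesssim m^{2\eta}\sum_N\min\{N^{-\beta},m\ell N\}\lesssim m^{2\eta}(m\ell)^{\beta/2}.
$$
If $m\ell>1$, then \eqref{holder} follows from $\|S_i\varphi\|_\infty\le4B$.
\end{proof}

Estimate \eqref{high} does not improve as $m$ grows, so the low frequencies need a separate argument. Define
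$$
T\chi=(\chi\circ f_\delta)\,f',\qquad P_m=\frac1m\sum_{j=0}^{m-1}T^j.
$$
These operators preserve the Lebesgue integral, and $(S_m\psi)'=mP_m(\psi')$. In the next lemma it is essential that the exponent $c$ is much larger than the exponent $\alpha$ of the hypothesis \eqref{hyp}.

\begin{lem}\label{lem:low}
If $\chi\in C^1(\Tt)$ is real and has zero integral, then
$$
\|P_m\chi\|_\infty\lesssim m^{-c}\big(\|\chi\|_\infty+\|\chi'\|_\infty\big)\quad\text{for }1\le m\le2n.
$$
\end{lem}

\begin{proof}
Assume that $\|\chi\|_\infty+\|\chi'\|_\infty\le1$ and put $a(m)=\|P_m\chi\|_\infty$. Since $a(m)\lesssim1$, we may suppose that $m$ exceeds a constant depending on $s$. Then the integers
$$
k=\lceil m^{1-1/(2\nu)}\rceil,\qquad p=\lceil m^{1-\alpha}\rceil
$$
lie between $2$ and $m/2\le n$. Put $\ell=m^{-1+2\alpha}$, so that $\ell_p\le\ell\le m^{-1/2}$. Let $\xi=P_k\chi$ and $\zeta=P_m\xi$.

For $j\le m$, the operator
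$$
(T^j-1)P_m=\frac1m\sum_{i=0}^{j-1}(T^{m+i}-T^i)
$$
has norm $\lesssim j/m$ on $C^0(\Tt)$. Consequently,
\begin{equation}\label{almost}
\|\zeta-P_m\chi\|_\infty\lesssim\frac km,\qquad\|T^j\zeta-\zeta\|_\infty\lesssim\frac pm\,a(k)\quad(j\le2p).
\end{equation}
The function $\zeta$ has zero integral, so it vanishes at some point $x$. By \eqref{almost}, $|\zeta(f_\delta^j(x))|\lesssim m^{-\alpha}a(k)$ for $j\le2p$. These points are $C\ell$-dense by Lemma~\ref{lem:orbits}(1). Hence
\begin{equation}\label{rec0}
a(m)\lesssim\frac km+m^{-\alpha}a(k)+\osc(\zeta;\ell).
\end{equation}

We have $T^j\xi=(\xi\circ f_\delta^j)\,e^{S_j\varphi}$ and $\|S_j\varphi\|_{C^\alpha}\lesssim1$ for $j<m$. This gives
$$
\osc(\zeta;\ell)\lesssim\osc(\xi;\ell)+\ell^\alpha a(k).
$$
For $\xi$ only the iterates $j<k$ occur, and there we use the better bound \eqref{holder}:
$$
\osc(\xi;\ell)\lesssim\ell+k^{2\eta}(k\ell)^{\beta/2}\lesssim m^{-1/2}+m^{2\eta+\alpha\beta-\beta/(4\nu)}\lesssim m^{-\beta/(8\nu)}.
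$$
The last step holds because $2\eta+\alpha\beta\le\alpha\le\beta/(8\nu)$. Inserting these estimates in \eqref{rec0}, we obtain
$$
a(m)\lesssim m^{-\alpha/2}a(k)+m^{-\beta/(8\nu)}.
$$
Apply this inequality $\nu$ times in succession. All the scales that occur are at least $m^{1/2}$, since $(1-\frac1{2\nu})^\nu\ge\frac12$. Therefore
$$
a(m)\lesssim m^{-\nu\alpha/4}+m^{-\beta/(16\nu)}\lesssim m^{-c}.\qedhere
$$
\end{proof}

Together, the last two lemmas improve the exponent in \eqref{hyp}.

\begin{lem}\label{lem:denjoy}
Let $2\le m\le n$, and let $q$ be given by Lemma~\ref{lem:orbits}(3). Then
\begin{enumerate}
\item $\osc(S_i\varphi;\ell_m)\lesssim m^{-3\alpha}$ for $0\le i\le2m$;
\item $\|S_q\varphi\|_\infty\lesssim m^{-3\alpha}$.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma~\ref{lem:low} with $\chi=\varphi_N'$, together with \eqref{dyadic}, gives
$$
\osc(S_i\varphi_N;\ell_m)\lesssim\ell_m\,i^{1-c}N^2\lesssim m^{\eta-c}N^2.
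$$
Use this bound for $N\le m^{c/4}$, and \eqref{high} for $N>m^{c/4}$. Summing over $N$,
$$
\osc(S_i\varphi;\ell_m)\lesssim m^{\eta-c/2}+m^{2\eta-c\beta/4}.
$$
By \eqref{constants}, $c\beta/4\ge4\alpha$. This proves (1).

The function $S_q\varphi=\log(f_\delta^q)'$ vanishes at some point $z$. Given $x$, choose $i\le2m$ with $\|x_i-z\|\lesssim\ell_m$. By \eqref{cocycle},
$$
S_q\varphi(x)=\big(S_q\varphi(x_i)-S_q\varphi(z)\big)+\big(S_i\varphi(x)-S_i\varphi(x_q)\big).
$$
Since also $\|x_q-x\|\lesssim\ell_m$, item (1) bounds both terms.
\end{proof}

\section{Proof of Theorem~\ref{thmB}}\label{proofB}

We first show that, for good parameters, a bound up to a fixed finite time persists forever.

\begin{prop}\label{prop}
There is $n_0$, depending only on $s,B,\lambda,\gamma$ and an upper bound for $A$, with the following property. If $\delta$ is good and $\|S_j\varphi\|_{C^\alpha}\le B-1$ for all $j\le n_0$, then $\|S_j\varphi\|_{C^\alpha}\le B$ for all $j\ge0$.
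\end{prop}

\begin{proof}
Assume \eqref{hyp} for some $n\ge2$, and let $j\le2n$. We claim that for every power of two $m_0$ with $2\le m_0\le n$ there is $j_0\le2m_0$ such that
\begin{equation}\label{reduce}
\|S_j\varphi-S_{j_0}\varphi\|_\infty\lesssim m_0^{-2\alpha}.
\end{equation}
If $j>2m_0$, let $m$ be the power of two with $2m<j\le4m$. Then $m_0\le m\le n$. Let $q$ be given by Lemma~\ref{lem:orbits}(3) for this $m$. By \eqref{cocycle} and Lemma~\ref{lem:denjoy}(2),
$$
\|S_j\varphi-S_{j-q}\varphi\|_\infty\lesssim m^{-3\alpha}.
$$
Replace $j$ by $j-q$, and repeat until the index is at most $2m_0$. Each $m$ is used at most $Cm^\eta$ times, because $q\gtrsim m^{1-\eta}$. Summing $m^{\eta-3\alpha}$ over the powers of two $m\ge m_0$ proves \eqref{reduce}.

Next we show that
\begin{equation}\label{better}
\osc(S_j\varphi;\ell)\lesssim\ell^{3\alpha/2}\quad\text{for $j\le2n$ and $0<\ell\le1/2$}.
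\end{equation}
There are three cases.
\begin{enumerate}
\item If $\ell\ge1/n$, let $m_0$ be the largest power of two not exceeding $1/\ell$. Then \eqref{reduce} and Lemma~\ref{lem:denjoy}(1), with $m=m_0$ and $i=j_0$, give the bound $C\ell^{2\alpha}$.
\item If $n^{-2}\le\ell<1/n$, Lemma~\ref{lem:denjoy}(1) with $m=n$ gives the bound $Cn^{-3\alpha}\le C\ell^{3\alpha/2}$.
\item If $\ell<n^{-2}$, then \eqref{holder} with $m=n$ gives the bound $C\ell^{\beta/4-\eta}\le C\ell^{3\alpha/2}$.
\end{enumerate}

By \eqref{better}, the functions $S_j\varphi$ with $j\le2n$ are bounded in $C^{3\alpha/2}$. We interpolate with \eqref{reduce}, using $\|\psi\|_{C^\alpha}\lesssim\|\psi\|_\infty^{1/3}\|\psi\|_{C^{3\alpha/2}}^{2/3}$, and find
$$
\|S_j\varphi-S_{j_0}\varphi\|_{C^\alpha}\le C_*m_0^{-2\alpha/3},
$$
where $C_*$ does not depend on $n$ or $m_0$. Fix a power of two $m_0\ge2$ for which the right side is at most $1$, and set $n_0=2m_0$.

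Under the assumption of the proposition, \eqref{hyp} holds for $n=n_0$. If it holds for some $n\ge n_0$, then $\|S_j\varphi\|_{C^\alpha}\le\|S_{j_0}\varphi\|_{C^\alpha}+1\le B$ for every $j\le2n$. So it holds for $2n$, and the proposition follows by induction.
\end{proof}

We now prove Theorem~\ref{thmB}. We begin with a standard criterion:
\begin{equation}\label{criterion}
\delta\in\LL_f\iff\sup_j\|S_j\varphi\|_{C^\alpha}<\infty\ \text{ and }\ z_q\ne0\text{ for all }q\ge1.
\end{equation}
Indeed, suppose that $h$ conjugates $f_\delta$ to an irrational rotation. Then the iterates of $f_\delta$ are uniformly Lipschitz and $S_j\varphi=\log h'-\log h'\circ f_\delta^j$, which gives the right side. Conversely, assume the right side, and put
$$
h_n=\frac1n\sum_{j=0}^{n-1}\big(F_\delta^j-F_\delta^j(0)\big).
$$
These maps are bounded in $C^{1+\alpha}$, and their derivatives are bounded away from zero. Also, $h_n\circ F_\delta-h_n=(F_\delta^n-\id)/n$ converges to the rotation number. Any limit of a subsequence thus conjugates $f_\delta$ to a rotation and is a $C^{1+\alpha}$ diffeomorphism. The rotation is irrational because $0$ is not periodic. In particular, $\LL_f$ is a Borel set.

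Let $f_*\in\Diff^s$ and $\varepsilon>0$. Write $S_j^*\varphi_*$ for the sums associated with $f_*$. By \eqref{criterion}, there are $B\ge2$ and a set $W\subset\LL_{f_*}$ with $\Leb(\LL_{f_*}\setminus W)<\varepsilon$ such that
$$
\sup_j\|S_j^*\varphi_*\|_{C^\alpha}\le B-2\quad\text{for every }\delta\in W.
$$
Choose a neighbourhood $\mathcal U$ of $f_*$ on which $A$ is bounded. By Lemma~\ref{lem:good}, we can fix $\lambda$ and $\gamma$ so that, for every $f\in\mathcal U$, the parameters that are not good have measure less than $\varepsilon$. Let $n_0$ be given by Proposition~\ref{prop}.

Since $H^{1/2+3\beta}\subset C^{3\beta}$, for each fixed $j$ the functions $S_j\varphi$ are bounded in $C^{3\beta}$, uniformly in $f\in\mathcal U$ and $\delta$. As $f\to f_*$, they converge to $S_j^*\varphi_*$ in $C^0$, uniformly in $\delta$. By interpolation the same holds in $C^\alpha$. After shrinking $\mathcal U$, we therefore have
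$$
\|S_j\varphi\|_{C^\alpha}\le B-1\quad\text{for all $f\in\mathcal U$, $\delta\in W$ and $j\le n_0$}.
$$
If $\delta\in W$ is good for $f$, Proposition~\ref{prop} gives $\|S_j\varphi\|_{C^\alpha}\le B$ for all $j$. Condition (2) in the definition of a good parameter then applies to every $q$, so $z_q\neq0$. By \eqref{criterion}, $\delta\in\LL_f$. Hence $\Leb(\LL_{f_*}\setminus\LL_f)<2\varepsilon$ for every $f\in\mathcal U$. \qed

\section{Proof of Theorem~\ref{thmA}}\label{proofA}

The set $\LL_{\id}$ consists of all irrational numbers in $[0,1]$, and $\LL_f\subset\E_f$. So the first assertion is Theorem~\ref{thmB} with $f_*=\id$.

By Theorem~\ref{thmB}, the set of $f\in\Diff^s$ with $\Leb(\LL_f)>0$ is open. Herman's theorem \cite{H77,H79} states that, for every orientation-preserving $C^\infty$ diffeomorphism $f$, the map $f_\delta$ is $C^\infty$-conjugate to an irrational rotation for a set of $\delta$ of positive measure. Our open set therefore contains all such diffeomorphisms, and these are dense in $\Diff^s$. \qed

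\section{Proof of Theorem~\ref{thmC}}\label{proofC}

We construct the maps at random. Fix a smooth function $\omega\ge0$, supported in $(-1,1)$, such that $\sum_{i\in\Zz}\omega(x-i)=1$. Let $K$ be a large integer. Let $(\xi_i)_{i\in\Zz/K\Zz}$ be independent uniform random signs, and put
$$
F(x)=x+\psi(x),\qquad\psi(x)=\varepsilon K^{-3/2}\sum_{i\in\Zz}\xi_i\,\omega(Kx-i),
$$
where $\varepsilon\in(0,1)$ is an absolute constant chosen below. For every choice of signs and $0\le s\le2$, the $C^s$ and $H^s$ norms of $\psi$ are $O(K^{s-3/2})$. So $F$ is the lift of a smooth diffeomorphism $f$, which tends to the identity as required. Let $\rho(\delta)$ be the rotation number of $F_\delta$. It is a nondecreasing function of $\delta$.

We use the following fact. There is an absolute constant $\kappa\in(0,1)$ such that, if a martingale starts at $M_0=0$ and has increments bounded by $a$ with conditional variances at least $a^2/2$, then for every $q\ge1$
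\begin{equation}\label{PZ}
\mathbb P(M_q\ge\kappa a\sqrt q)\ge2\kappa.
\end{equation}
Indeed, $\mathbb EM_q=0$, $\mathbb EM_q^2\ge qa^2/2$ and $\mathbb EM_q^4=O(q^2a^4)$. By H\"older's inequality, $\mathbb EM_q^+=\frac12\mathbb E|M_q|$ is at least a constant times $a\sqrt q$. The Paley--Zygmund inequality then gives \eqref{PZ}. We take $\varepsilon=\sqrt\kappa$.

Fix coprime integers $0<p<q$ with $K/40\le q\le K/20$, and put
$$
\sigma=\varepsilon K^{-3/2}\sqrt q\le\frac{\varepsilon}{K},\qquad\delta_\pm=\frac{p\pm\kappa\sigma}{q}.
$$
Let $\pi$ be the nearest-point projection of $\Rr$ onto $[-1/K,1/K]$. Define $M_0=0$ and
$$
M_{j+1}=M_j+\psi\big(j\delta_-+\pi(M_j)\big),\qquad0\le j<q.
$$
The argument of $\psi$ lies within $2/K$ of $jp/q$. So, apart from $M_j$, the $j$-th increment involves only the signs indexed by
$$
I_j=\{i\in\Zz/K\Zz\colon\|i/K-jp/q\|<3/K\}.
$$
These sets are pairwise disjoint, since $1/q\ge20/K$. At each point, $\psi$ involves at most two signs, with weights that add up to $1$. Thus $(M_j)$ is a martingale to which \eqref{PZ} applies, with $a=\varepsilon K^{-3/2}$. Kolmogorov's inequality gives
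$$
\mathbb P\Big(\max_{j\le q}|M_j|>1/K\Big)\le K^2\sigma^2\le\kappa.
$$
So, with probability at least $\kappa$, we have both $\max_j|M_j|\le1/K$ and $M_q\ge\kappa\sigma$. On this event $F_{\delta_-}^j(0)=j\delta_-+M_j$ for all $j\le q$. Hence $F^q_{\delta_-}(0)\ge p$, and $\rho(\delta_-)\ge p/q$.

Now repeat the construction with the parameter $\delta_+$ and the initial point $1/(2q)$, and apply \eqref{PZ} to the negative of the martingale. We obtain an event of probability at least $\kappa$ on which $\rho(\delta_+)\le p/q$. It depends only on the signs $\xi_i$ such that $\|i/K-jp/q-1/(2q)\|<3/K$ for some $j$. None of these indices lies in $\bigcup_jI_j$, because $1/(2q)\ge10/K$. So the two events are independent. With probability at least $\kappa^2$, the function $\rho$ is equal to $p/q$ on $[\delta_-,\delta_+]\subset[0,1]$, an interval of length at least $2\kappa\varepsilon K^{-2}$.

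The number of fractions $p/q$ considered is at least a constant times $K^2$, and their preimages under $\rho$ are disjoint. Summing expectations, we find an absolute constant $c_0>0$ and, for each large $K$, a choice of signs such that
$$
\Leb\{\delta\in[0,1]\colon\rho(\delta)\in\mathbb Q\}\ge c_0.
$$
Let $f_K$ be the corresponding diffeomorphism.

It remains to see that $R_\delta\circ f_K$ is asymptotically periodic for almost every $\delta$ in this set. If $\rho(\delta)=p/q$, every orbit converges to a periodic orbit. The periodic points are the solutions of $t(x)=\delta$, where $t$ is the smooth periodic function defined by $F^q_{t(x)}(x)=x+p$. By Sard's theorem, for almost every $\delta$ this equation has finitely many solutions in $\Tt$. \qed

\end{document}
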